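\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\dc}{\mathrm{d}^{c}}
\newcommand{\ddc}{\mathrm{d}\mathrm{d}^{c}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\WW}{\mathcal{W}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\title{A sharp dimension-free scalar curvature bound\\ for K\"ahler--Ricci shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a K\"ahler--Ricci shrinker with Gaussian density $\Theta$ has
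scalar curvature at most $C\Theta^{-2}$, where $C$ is an absolute constant.
The exponent is optimal, and no dimension-free bound in terms of $\Theta$
holds for Riemannian shrinkers. The same inequality controls the Type~I
constant at every finite-time singularity of a compact K\"ahler--Ricci flow.
We also show that the best bound depending only on the complex dimension $n$
grows at least like $e^{cn}$ and at most like $e^{Cn\log n}$.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

In this paper a K\"ahler--Ricci shrinker $(X^n,J,g,f)$ is a complete connected
K\"ahler manifold of complex dimension $n$ with a function $f$ such that
\begin{equation}\label{eq:shrinker}
   \Ric+\nabla^2f=\tfrac12g,\qquad R+|\nabla f|^2=f .
\end{equation}
One has $R\ge0$ by \cite{Chen}, and $f$ is proper by \cite{CaoZhou}. The
Gaussian density of Cao--Hamilton--Ilmanen \cite{CHI} is
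\[
   \Theta=(4\pi)^{-n}\int_Xe^{-f}\,\d V\in(0,1].
\]
Its logarithm is Perelman's entropy $\mu(g,1)$; see \cite{LW1}.

\subsection{Scalar curvature and Gaussian density}

Guo--Phong--Song--Sturm \cite{GPSS} bounded the scalar curvature of compact
K\"ahler--Ricci shrinkers in terms of $n$. Li--Zhang \cite[Theorem~1.1]{LZ}
recently removed the compactness assumption. They first bound $R$ in terms of
$n$ and $\Theta$, using the one-form method of Jian--Song \cite{JS1}, and then
apply J.~Zhang's dimensional lower bound for $\Theta$; see \cite[(1.4)]{LZ}.
The first step passes to a singular limit of flows of a fixed dimension. It
therefore gives no information about the size of the bound or its dependence
on $n$.

Our main result is that the density alone controls the scalar curvature, with
a sharp exponent.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ such that every K\"ahler--Ricci shrinker,
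of any dimension, satisfies
\begin{equation}\label{eq:main}
   \sup_XR\le C_0\,\Theta^{-2}.
\end{equation}
One can take $C_0=10^{22}$.
\end{theorem}

On $\mathbb P^n$ we have $R=n$ and $\Theta=e^{-n}(n+1)^n/n!$, so
$R\,\Theta^2\to e^2/2\pi$ as $n\to\infty$. Thus \eqref{eq:main} is optimal up
to the value of $C_0$. The K\"ahler hypothesis cannot be dropped: the round
sphere $S^m$ has $R=m/2$, while its density tends to $\sqrt{2/e}$. We do not
determine the best value of $C_0$. Nor do we settle whether each individual
Riemannian shrinker has bounded scalar curvature, which remains open.

\begin{corollary}\label{cor:diam}
A compact K\"ahler--Ricci shrinker satisfies
$\diam(X,g)\le14\sqrt{C_0}\,\Theta^{-1}$.
\end{corollary}

This also has the correct order on $\mathbb P^n$, whose diameter is comparable
to $\sqrt n$.

We take from \cite{JS1,LZ} the idea of measuring, in a conjugate heat kernel
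measure, the distance from $\dc F$ to the exact forms, where $F$ is the
potential of the flow. The way we estimate this distance is different and uses
no limit spaces. The first new ingredient is an $L^1$ Bochner inequality,
Lemma~\ref{lem:bochner}. For closed one-forms it gives a monotonicity formula
on any compact Ricci flow. If $B(\tau)$ is the least weighted energy in a
cohomology class and $\WW$ is the pointed entropy, then
\[
   e^{-2\WW(\tau)}B(\tau)/\tau\quad\text{is nondecreasing in }\tau;
\]
see Corollary~\ref{cor:monotone}. This formula is the origin of the exponent
$2$.

The form $\dc F$ is not closed, and its differential has size $\sqrt n$ even
on $\mathbb C^n$. The second ingredient is to subtract $\tau\dc b$, where $b$
is the heat kernel potential. This correction is orthogonal to all exact
forms, and it cancels every term that involves the dimension; see
Lemma~\ref{lem:identities}.

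\subsection{Finite-time singularities}

Perelman proved a Type~I scalar curvature bound for the K\"ahler--Ricci flow
in the anticanonical class of a Fano manifold; see \cite{ST}. Jian--Song
\cite{JS1} extended it to all finite-time singularities, with a constant
depending on the initial metric. Our second result bounds the asymptotic
Type~I constant by the entropy alone. Recall that $\mu(g_t,T-t)$ is
nondecreasing in $t$ and nonpositive \cite{Perelman}.

\begin{theorem}\label{thm:flow}
Let $g_t$, $0\le t<T<\infty$, be a maximal K\"ahler--Ricci flow on a compact
connected K\"ahler manifold, and put $\mu_*=\lim_{t\uparrow T}\mu(g_t,T-t)$.
Then
\[
   \limsup_{t\uparrow T}\,(T-t)\max_XR(\cdot,t)\le C_0\,e^{-2\mu_*}.
\]
\end{theorem}

The proofs of Theorems~\ref{thm:main} and~\ref{thm:flow} do not use the
scalar curvature bounds of \cite{LZ,JS1}.

\subsection{The dimensional constant}

Let $C_n$ be the supremum of $R$ over all K\"ahler--Ricci shrinkers of complex
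dimension $n$. This is the best constant in the theorem of Li--Zhang. Einstein
metrics give only $C_n\ge n$. The true growth is much faster, and we determine
$\log C_n$ up to a factor of order $\log n$.

\begin{theorem}\label{thm:growth}
For every $n\ge1$,
\[
   \tfrac12\,3^{n/3}-n-2\le C_n\le C_0\,(en^3)^{2n}.
\]
\end{theorem}

\subsection*{Organization}
Section~\ref{sec:heat} lists the heat kernel facts we need and proves the
Bochner inequality. Section~\ref{sec:energy} extends the monotonicity formula
to almost closed forms. Section~\ref{sec:scalar} applies this extension to
prove Theorems~\ref{thm:main} and~\ref{thm:flow}. Section~\ref{sec:growth}
proves Theorem~\ref{thm:growth}.

\subsection*{Notations and conventions}
The flow equation is $\partial_tg=-2\Ric$, and $\square=\partial_t-\Delta$.
All operators and norms are Riemannian. Our metric is twice the one in
\cite{LZ}, so our $R$ and $f$ are their $\mathrm R_\omega$ and $f+n$. We write
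$\dc v=-\d v\circ J$, and $\Delta_\d$ is the nonnegative Hodge Laplacian. The
adjoint of $\d$ for the measure $e^{-b}\d V$ is $\delta_b$.

The symmetric and skew parts of a two-tensor are denoted by $\Sym$ and $\Alt$.
For a symmetric two-tensor $H$, put $H^J(V,V')=-H(V,JV')$. Then $|H^J|=|H|$
and $\nabla\dc v=(\nabla^2v)^J$. The tensor $H^J$ is skew if $H$ is
$J$-invariant, and symmetric if $H$ is $J$-anti-invariant.

Norms $\|\cdot\|_p$ refer to the conjugate heat kernel measure at the time in
question. We abbreviate $\|\cdot\|_2$ to $\|\cdot\|$ and write $(\cdot,\cdot)$
for its inner product. A prime denotes $\d/\d\tau$.

\section{Heat kernel measures and weighted one-forms}\label{sec:heat}

\subsection{Entropy and functional inequalities}

Let $g_t$ be either a Ricci flow on a compact manifold of real dimension $2n$
or the canonical ancient flow of a shrinker. Fix $(x_0,t_0)$ and let
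$\tau=t_0-t$. Write the conjugate heat kernel measure based at $(x_0,t_0)$ as
$\d\nu=(4\pi\tau)^{-n}e^{-b}\,\d V$, and set
\begin{gather*}
   \bar R=\int R\,\d\nu,\qquad \NN=\int b\,\d\nu-n,\qquad
   \WW=\int\bigl(\tau(R+|\nabla b|^2)+b-2n\bigr)\,\d\nu,\\
   E=\Ric+\nabla^2b-\frac g{2\tau},\qquad u=2\tau\|E\|,\qquad z=\NN-\WW .
\end{gather*}
We use the following known facts. The entropy and the mean scalar curvature
satisfy
\begin{gather}
   \WW\le0,\qquad \WW'=-\frac{u^2}{2\tau},\qquad
   \tau\NN(\tau)=\int_0^\tau\WW\,\d\sigma,\label{eq:W}\\
   \bar R(\tau)=R(x_0,t_0)-2\int_0^\tau\|\Ric\|^2\,\d\sigma,\label{eq:Rbar}
\end{gather}
with $\WW$ locally absolutely continuous. For $0\le v\in W^{1,2}(\nu)$, the
Poincar\'e and logarithmic Sobolev inequalities read
\begin{equation}\label{eq:poincare}
   \|v\|^2\le\|v\|_1^2+2\tau\|\nabla v\|^2,\qquad
   \int v^2\log\frac{v^2}{\|v\|^2}\,\d\nu\le4\tau\|\nabla v\|^2 .
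\end{equation}
For compact flows, see \cite{Perelman,HN,Bamler}. For shrinkers, with no
curvature assumption, see \cite{LW1,LW2} and the account in
\cite[Section~2]{LZ}, where \eqref{eq:Rbar} appears in the proof of
Proposition~2.8. In that case the formula for $\WW'$ is Perelman's pointwise
identity integrated against the cutoffs of \cite[Section~2.1]{LZ}. The error
terms vanish by \cite[Lemma~2.4]{LZ}. On a shrinker one also has
$\WW\ge\log\Theta$.

The definitions and \eqref{eq:W} give
\begin{equation}\label{eq:z}
   z=n-\tau\bigl(\bar R+\|\nabla b\|^2\bigr)
    =\frac1{2\tau}\int_0^\tau u^2\,\d\sigma\ge0,
   \qquad\text{so}\qquad \bar R\le\frac n\tau .
\end{equation}
Apply Jensen's inequality to $\log(1/v)$ and the probability measure
$\|v\|^{-2}v^2\,\d\nu$. The logarithmic Sobolev inequality then yields
\begin{equation}\label{eq:lsi}
   \|v\|_1\ge\|v\|\exp\bigl(-2\tau\|\nabla v\|^2/\|v\|^2\bigr).
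\end{equation}

Finally, for a smooth family of one-forms $\gamma$, the Weitzenb\"ock formula
gives
\[
   \square|\gamma|^2=-2|\nabla\gamma|^2
   +2\langle\partial_t\gamma+\Delta_\d\gamma,\gamma\rangle .
\]
On a compact flow it follows that
\begin{equation}\label{eq:hodge}
   \bigl(\|\gamma\|^2\bigr)'
   =2\|\nabla\gamma\|^2-2(\partial_t\gamma+\Delta_\d\gamma,\gamma).
\end{equation}

\subsection{An $L^1$ Bochner inequality}

The usual weighted Bochner formula contains $\int E(\beta,\beta)\,\d\nu$,
which is not controlled by $\|E\|$ and $\|\beta\|$. We test instead against a
regularization of $\beta/|\beta|$.

\begin{lemma}\label{lem:bochner}
Fix $\tau$ with $u<\infty$. Let $\beta$ be a smooth one-form with
$\beta,\nabla\beta\in L^2(\nu)$ and $\delta_b\beta=0$. Then
\begin{equation}\label{eq:bochner}
   \|\beta\|_1\le u\|\beta\|+\sqrt{8\tau}\,\|\Alt\nabla\beta\| .
\end{equation}
\end{lemma}

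\begin{proof}
Identify one-forms with vector fields. Commuting derivatives gives, for every
$\gamma$,
\[
   -\delta_b(\nabla_\gamma\beta)
   =\nabla_i\gamma_j\nabla_j\beta_i-\gamma(\delta_b\beta)
     +(\Ric+\nabla^2b)(\beta,\gamma).
\]
Hence, if $\gamma$ has compact support,
\begin{equation}\label{eq:weak}
   \int\Bigl(\nabla_i\gamma_j\nabla_j\beta_i
     +\frac{\langle\beta,\gamma\rangle}{2\tau}+E(\beta,\gamma)\Bigr)\d\nu=0 .
\end{equation}
For $M>0$, take $\gamma=\zeta\beta$ with $\zeta=(|\beta|^2+M^2)^{-1/2}$. Then
$|\gamma|\le1$ and $\nabla\gamma\in L^2(\nu)$. By completeness there are
exhausting cutoffs whose gradients tend uniformly to zero, so \eqref{eq:weak}
holds for this $\gamma$ too.

Let $N_{ij}=\nabla_i\beta_j$ and $\Pi=I-\zeta^2\beta\otimes\beta$. Then
$0\le\Pi\le I$ and $\nabla\gamma=\zeta N\Pi$. Put $N_+=\Sym N$ and
$N_-=\Alt N$. Since $N_+N_-+N_-N_+$ is skew and $\Pi$ is symmetric,
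\[
   \nabla_i\gamma_j\nabla_j\beta_i=\zeta\tr(N^2\Pi)
   =\zeta\tr(N_+^2\Pi)+\zeta\tr(N_-^2\Pi)\ge-M^{-1}|N_-|^2 .
\]
Also $|\beta|-M\le\zeta|\beta|^2\le|\beta|$. Thus \eqref{eq:weak} gives
\[
   \|\beta\|_1\le2\tau\|E\|\,\|\beta\|+M+2\tau M^{-1}\|N_-\|^2 .
\]
Taking the infimum over $M$ proves \eqref{eq:bochner}.
\end{proof}

The next corollary is the model for Section~\ref{sec:energy}. Closed one-forms
along the Ricci flow were studied earlier, through their supremum norm, by
Ilmanen--Knopf \cite{IK}.

\begin{corollary}\label{cor:monotone}
On a compact Ricci flow, fix a class in $H^1(X,\mathbb R)$. Let $B(\tau)$ be
the minimum of $\|\beta\|^2$ over closed forms in this class. Then
$e^{-2\WW}B/\tau$ is nondecreasing.
\end{corollary}

\begin{proof}
The minimizer $\beta$ is smooth in $\tau$ and satisfies $\delta_b\beta=0$. The
form $\partial_t\beta+\Delta_\d\beta$ is exact, so $B'=2\|\nabla\beta\|^2$ by
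\eqref{eq:hodge}. The Poincar\'e inequality for $|\beta|$ and
Lemma~\ref{lem:bochner} give
\[
   B\le u^2B+\tau B'=-2\tau\WW'B+\tau B'.\qedhere
\]
\end{proof}

\section{The energy inequality for almost closed forms}\label{sec:energy}

We keep the setting of Section~\ref{sec:heat}. Fix $\lambda>0$, which will be
the time remaining from $t_0$ until the singularity, and put
\[
   Q=\lambda R(x_0,t_0),\qquad \rho(\tau)=\lambda\|\Ric\| .
\]
No constant in this section depends on the dimension.

\begin{proposition}\label{prop:energy}
Let $Q>0$ and $3\lambda<\tau_*\le\infty$. Suppose that $\WW\ge-A$ on
$(0,\tau_*)$ and that
\begin{equation}\label{eq:H0}
   -\frac{2Q}\tau\le\bar R(\tau)\le\frac{2Q}{\lambda+\tau}
   \qquad\text{for }3\lambda\le\tau<\tau_* .
\end{equation}
Let $U:(0,\tau_*)\to[0,\infty)$ be nondecreasing, and write $y=U/\tau$. Assume
that for almost every $\tau$ there are a number $q\ge\rho$ and a smooth
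one-form $\beta$ with $\delta_b\beta=0$ such that
\begin{gather}
   U'\ge2q^2,\qquad
   \bigl|\tau^{-1}\|\beta\|^2-(y-z)\bigr|\le1+\sqrt y,\label{eq:H1}\\
   \|\nabla\beta\|\le q+\tfrac12(u+1),\qquad
   \|\Alt\nabla\beta\|\le\rho+\tfrac12(u+1).\label{eq:H2}
\end{gather}
Then at least one of the following holds:
\begin{enumerate}
\item[\rm(a)] $Q\le10^{22}e^{2A}$;
\item[\rm(b)] $y(\tau)\ge c(A)\,\tau/\lambda$ on $[3\lambda,\tau_*)$, where
$c(A)>0$ depends only on $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $[3\lambda,\tau_*)$, set
\[
   s=\log\tau,\qquad\kappa=y^{-1/2},\qquad\eta=3\rho\kappa,\qquad
   r=1-2q^2/y .
\]
Then $r\le1$, and $\frac{\d}{\d s}\log y\ge-r$ almost everywhere.

\medskip\noindent\emph{Step 1: integral bounds.}
By \eqref{eq:Rbar}, \eqref{eq:H0} and $U'\ge2\rho^2$,
\begin{equation}\label{eq:start}
   U(3\lambda)\ge\lambda^2\bigl(R(x_0,t_0)-\bar R(3\lambda)\bigr)
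   \ge\frac{\lambda Q}2,\qquad
   \int_\tau^{\tau_*}\rho^2\,\d\sigma\le\frac{2\lambda^2Q}\tau
   \quad(\tau\ge3\lambda).
\end{equation}
Apply Cauchy--Schwarz on each interval $[3\cdot2^j\lambda,6\cdot2^j\lambda]$.
This gives
\begin{equation}\label{eq:eta}
   \int\eta\,\d s=3\int_{3\lambda}^{\tau_*}\frac{\rho\,\d\tau}{\sqrt{\tau U}}
   \le3\Bigl(\frac{4\log2}3\Bigr)^{1/2}\sum_{j\ge0}2^{-j/2}\le10 .
\end{equation}
By \eqref{eq:W}, $\int_0^\tau u^2\,\d\sigma/\sigma\le2A$. By \eqref{eq:z},
$2z(\tau)\le1+\int_0^\tau(u^2-1)_+\,\d\sigma/\sigma$. Combining the two,
\begin{equation}\label{eq:cost}
   \int_0^\tau\min\{1,u^2\}\,\frac{\d\sigma}\sigma\le2A+1-2z(\tau).
\end{equation}

\medskip\noindent\emph{Step 2: an estimate at one time.}
Consider a time at which \eqref{eq:H1} and \eqref{eq:H2} hold and
\begin{equation}\label{eq:large}
   y>\max\{10^6,z^2\}.
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
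   (1-600\kappa)\,r\le\min\{1,u^2\}+3\eta,
   \qquad\text{and}\qquad r\le-1\ \text{ if }\ u+\eta<\tfrac19 .
\end{equation}
Both statements are clear if $u>1$ or $r\le-1$. So assume that $u\le1$ and
$r>-1$. Then $q<\sqrt y$ and $\kappa<10^{-3}$, and
\eqref{eq:H1}--\eqref{eq:H2} imply
\[
   \Bigl|\frac{\|\beta\|^2}U-1\Bigr|\le3\kappa,\qquad
   \frac{2\tau\|\nabla\beta\|^2}U\le\frac{2(q+1)^2}y\le1-r+5\kappa .
\]
Let $a=\|\beta\|_1/\sqrt U$. Apply the Poincar\'e inequality and
\eqref{eq:lsi} to $|\beta|$, and Lemma~\ref{lem:bochner} to $\beta$. In this
order, they give
\begin{gather*}
   r\le a^2+8\kappa,\qquad
   a\ge\sqrt{1-3\kappa}\,\exp\Bigl(-\frac{2+5\kappa}{1-3\kappa}\Bigr)
     \ge\frac18,\\
   a\le u\sqrt{1+3\kappa}+\sqrt8\,(\rho+1)\kappa\le u+\eta+5\kappa .
\end{gather*}
The lower bound for $a$ turns the additive errors into multiplicative ones:
\[
   r\le(1+512\kappa)a^2,\qquad(1-40\kappa)a\le u+\eta .
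\]
In particular $u+\eta>\frac19$, which proves the second statement of
\eqref{eq:claim}. Since $(1-600\kappa)(1+512\kappa)\le(1-40\kappa)^2$, we also
get $(1-600\kappa)r\le(u+\eta)^2$. If $\eta\le1$, the right side is at most
$u^2+3\eta$. If $\eta>1$, we use $r\le1$ instead. This proves the claim.

\medskip\noindent\emph{Step 3: integration.}
Let $\Phi$ be a smooth increasing function. Locally, $\Phi(y)$ is the sum of a
nondecreasing function and a Lipschitz function of $\tau$. Its increment over
an interval is therefore at least the integral of its pointwise derivative.

Suppose first that \eqref{eq:large} holds on all of $[3\lambda,\tau_*)$. By
Step~1, the set where $u+\eta\ge\frac19$ has $\d s$-measure at most
$18^2\cdot2A+18\cdot10$. We have $r\le1$ on this set and $r\le-1$ almost
everywhere off it. Integrating $\frac{\d}{\d s}\log y\ge-r$ gives (b).

Otherwise, let $\tau_1\in[3\lambda,\tau_*)$ be the infimum of the times at
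which \eqref{eq:large} fails, and put $z_1=z(\tau_1)$. Since $U$ is
nondecreasing and $z$ is continuous,
\[
   y(\tau_1-)\le y(\tau_1)\le\max\{10^6,z_1^2\}.
\]
Take $\Phi(y)=\log y+1200\,y^{-1/2}$, which is increasing for $y\ge10^6$. By
\eqref{eq:claim}, almost everywhere on $[3\lambda,\tau_1)$,
\[
   \frac{\d}{\d s}\Phi(y)\ge-(1-600\kappa)\,r\ge-\min\{1,u^2\}-3\eta .
\]
Now \eqref{eq:eta} and \eqref{eq:cost} give
\[
   \log y(3\lambda)
   \le\log\max\{10^6,z_1^2\}+2+(2A+1-2z_1)+30\le\log10^6+33+2A .
\]
This also holds when $\tau_1=3\lambda$, because $2A+1-2z_1\ge0$ by
\eqref{eq:cost}. By \eqref{eq:start}, $Q\le6y(3\lambda)$. Since
$6\cdot10^6e^{33}<10^{22}$, we obtain (a).
\end{proof}

\section{The scalar curvature bounds}\label{sec:scalar}

From now on the flow is K\"ahler. Define
\[
   H=\tfrac12g-(\lambda+\tau)\Ric,\qquad
   G(\tau)=n\tau-(2\lambda\tau+\tau^2)\bar R(\tau).
\]
We have $2\|H\|^2=n-2(\lambda+\tau)\bar R+2(\lambda+\tau)^2\|\Ric\|^2$.
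Together with \eqref{eq:Rbar}, this gives
\begin{equation}\label{eq:G}
   G'=2\|H\|^2-2\rho^2,\qquad G(0+)=0 .
\end{equation}

\subsection{The corrected one-form}

Let $F$ be a smooth function on the spacetime, with $\d F\in L^2(\nu)$ and
$\Delta F\in L^1(\nu)$ at each time. Write the $J$-invariant part of
$\nabla^2F$ as $H-\vartheta$. The error $\vartheta$ will vanish for shrinkers.

At each time, let $\d\psi$ be the orthogonal projection of $\dc F$ onto the
closure of $\d C_c^\infty(X)$ in $L^2(\nu)$. Set
\[
   \alpha=\dc F-\d\psi,\qquad B=\|\alpha\|^2,\qquad S=\Sym\nabla\alpha,
   \qquad q^2=\rho^2+\|S\|^2 .
\]
The form $\alpha$ is smooth and satisfies $\delta_b\alpha=0$. Up to a factor
$\tau$, the function $B$ is the energy used in \cite{LZ}, following
\cite{JS1}. Separating the skew and symmetric parts, we have
\begin{equation}\label{eq:alpha}
   \nabla\alpha=(H-\vartheta)^J+S,\qquad
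   \|\nabla\alpha\|^2=\|H-\vartheta\|^2+\|S\|^2 .
\end{equation}

\begin{lemma}\label{lem:identities}
The form $\beta=\alpha-\tau\dc b$ satisfies $\delta_b\beta=0$ and
\begin{align}
   \nabla\beta&=S-(\lambda\Ric+\tau E+\vartheta)^J,\label{eq:nablabeta}\\
   \|\beta\|^2&=B-G-\tau z+2\tau\int\tr\vartheta\,\d\nu .\label{eq:normbeta}
\end{align}
In particular, \eqref{eq:H2} holds whenever $\|\vartheta\|\le\frac12$.
\end{lemma}

\begin{proof}
The field $J\nabla b$ is divergence free and orthogonal to $\nabla b$, so
$\delta_b\dc b=0$. Equation~\eqref{eq:nablabeta} follows from
\eqref{eq:alpha} and the identity $H-\tau\nabla^2b=-\lambda\Ric-\tau E$. It
implies \eqref{eq:H2}, because $\Ric^J$ is skew and $\tau\|E\|=u/2$.

By \eqref{eq:z}, $\dc b\in L^2(\nu)$, so $(\d\psi,\dc b)=0$. Integrating by
parts with cutoffs,
\[
   (\alpha,\dc b)=(\d F,\d b)=\int\Delta F\,\d\nu
   =n-(\lambda+\tau)\bar R-\int\tr\vartheta\,\d\nu .
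\]
Equation~\eqref{eq:z} also gives $\tau^2\|\d b\|^2=\tau(n-z)-\tau^2\bar R$.
Expanding $\|\alpha-\tau\dc b\|^2$ now proves \eqref{eq:normbeta}.
\end{proof}

\subsection{Shrinkers}

Let $g_t=|t|\phi_t^*g$, $t<0$, be the canonical flow of a K\"ahler--Ricci
shrinker, with $\phi_{-1}=\mathrm{Id}$, and let $F=|t|\phi_t^*f$. Take
$t_0=-1$ and $\lambda=1$. By \cite[Lemma~2.5]{LZ},
\begin{equation}\label{eq:F}
   \nabla^2F=H,\qquad|\d F|^2=F-(1+\tau)^2R,\qquad
   \int F\,\d\nu=f(x_0)+n\tau .
\end{equation}
In particular $\vartheta=0$.

We also use the following statement from \cite[Lemma~2.6]{LZ}. Start with
$\alpha$ at backward time $\sigma$, and let $\psi$ evolve forward by the heat
equation. The resulting forms $\gamma_\tau=\dc F-\d\psi$, for $\tau<\sigma$,
differ from $\dc F$ by elements of the closure of $\d C_c^\infty(X)$. They
satisfy
\begin{equation}\label{eq:LZenergy}
   \|\gamma_\tau\|^2+2\int_\tau^\sigma\|\nabla\gamma\|^2\le B(\sigma).
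\end{equation}

\begin{lemma}\label{lem:B}
For $0<\tau_1<\tau_2$, we have
$B(\tau_2)-B(\tau_1)\ge2\int_{\tau_1}^{\tau_2}\|\nabla\alpha\|^2\,\d\tau$.
\end{lemma}

\begin{proof}
Since $B(\tau)\le\|\gamma_\tau\|^2$, the function $B$ is nondecreasing. Take a
partition $\tau_1=\sigma_0<\dots<\sigma_k=\tau_2$. On
$(\sigma_{j-1},\sigma_j]$, let $\gamma$ be the evolution started at
$\sigma_j$. Summing \eqref{eq:LZenergy} gives
\[
   B(\tau_2)-B(\tau_1)\ge2\int_{\tau_1}^{\tau_2}\|\nabla\gamma\|^2\,\d\tau .
\]
By orthogonality,
$\|\gamma_\tau-\alpha_\tau\|^2=\|\gamma_\tau\|^2-B(\tau)\le
B(\sigma_j)-B(\tau)$. Let the mesh tend to zero. Then
$\gamma_\tau\to\alpha_\tau$ in $L^2(\nu)$ at every continuity point of $B$,
and there $\|\nabla\alpha_\tau\|\le\liminf\|\nabla\gamma_\tau\|$. Fatou's
lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $x_0\in X$, so that $Q=R(x_0)$, and put $U=B-G$. By Lemma~\ref{lem:B},
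\eqref{eq:alpha} and \eqref{eq:G},
\[
   U(\tau_2)-U(\tau_1)\ge2\int_{\tau_1}^{\tau_2}q^2\,\d\tau,\qquad U(0+)\ge0 .
\]
Lemma~\ref{lem:identities} gives $\|\beta\|^2=U-\tau z$. Hence \eqref{eq:H1}
and \eqref{eq:H2} hold with $\tau_*=\infty$. Moreover $B\le\|\d F\|^2$, so
\eqref{eq:F} gives
\[
   U\le f(x_0)-\bar R\le f(x_0).
\]
This excludes alternative (b) of Proposition~\ref{prop:energy}. Since
$\WW\ge\log\Theta$ and $\bar R\ge0$, we have proved that
\begin{equation}\label{eq:conditional}
   R(x_0)\le C_0\Theta^{-2}\qquad\text{whenever}\qquad
   \bar R(\tau)\le\frac{2R(x_0)}{1+\tau}\ \text{ for all }\tau\ge3 .
\end{equation}

We use this twice. If $R(x_0)\ge n$, the condition follows from
$\bar R\le n/\tau$. Therefore $\Lambda=\sup_XR$ is finite. By self-similarity,
$\bar R\le\Lambda/(1+\tau)$ for every base point. The condition in
\eqref{eq:conditional} thus holds whenever $R(x_0)\ge\Lambda/2$. Letting
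$R(x_0)\to\Lambda$ proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diam}]
Let $\Lambda=\max R$. Since $\Delta f=n-R$, we have $n\le\Lambda$. At a
maximum point of $f$ we have $f=R$, so $|\nabla f|^2\le f\le\Lambda$
everywhere.

Take a minimizing geodesic of length $d\ge2\sqrt n$. Let $\varphi$ vanish at
its ends, grow linearly over a length $\sqrt n$ from each end, and equal one
in between. The second variation formula and \eqref{eq:shrinker} give
\[
   \frac d2-\frac{2\sqrt n}3=\frac12\int\varphi^2
   \le2n\int\dot\varphi^2-2\int\varphi\dot\varphi\dot f
   \le4\sqrt n+2\sqrt\Lambda .
\]
Hence $\diam(X,g)\le14\sqrt\Lambda$, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Compact flows}

Let $g_t$ be as in Theorem~\ref{thm:flow}, with K\"ahler form $\omega_t$ and
Ricci form $\Ric(\omega_t)$. By Hacon--Xie \cite[Theorem~1.4]{HX}, the
limiting class is $\pi^*[\omega_Y]$, where $\pi:X\to Y$ is a holomorphic map
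onto a compact normal K\"ahler space $(Y,\omega_Y)$. The parabolic Schwarz
lemma gives $\pi^*\omega_Y\le C\omega_t$ on $[0,T)$; see
\cite[Proposition~2.1]{JS2}. Smooth functions on $Y$ are understood through
local embeddings.

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Denote the upper limit by $\Lambda$. We may assume $1<\Lambda\le\infty$.
Choose base points $(x_i,t_i)$ such that, with $\lambda_i=T-t_i$,
\[
   \lambda_i\to0,\qquad Q_i=\lambda_iR(x_i,t_i)\to\Lambda,\qquad
   \pi(x_i)\to y_0\in Y .
\]
We will apply Proposition~\ref{prop:energy} with $\tau_*=t_i-\bar t$, where
$\bar t<T$ is fixed close to $T$ and $i$ is large. We omit the index $i$ where
possible.

\medskip\noindent\emph{The potential.}
Subtract from $\omega_Y$ the $\ddc$ of a cut-off local potential, and pull
back. This gives a form $\theta$ in the limiting class that vanishes over a
neighborhood of $y_0$. Let $\chi$ be the pullback of a smooth function
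$Y\to[0,1]$, chosen so that $\chi=0$ near $\pi^{-1}(y_0)$ and $\chi=1$ on the
support of $\theta$. By the Schwarz lemma, $|\theta|$, $|\nabla\chi|$ and
$|\Delta\chi|$ are bounded uniformly in time.

Define $F$ by
\[
   \ddc F=\omega_t-2(T-t)\Ric(\omega_t)-\theta,\qquad\partial_tF=-(T-t)R .
\]
The first equation is solvable at $t=0$. The second preserves it, because
$\partial_t\Ric(\omega_t)=\frac12\ddc R$. Thus
$\theta=2\vartheta(J\cdot,\cdot)$ and $\square F=-n+\tr\vartheta$.

\medskip\noindent\emph{The error is small.}
In this paragraph constants may depend on the flow and on $\chi$, but not on
$i$ or $\bar t$. For large $i$ we have $\chi(x_i)=0$, so $\|\chi\|^2\le C\tau$.
Since $R\ge-C$, \eqref{eq:z} gives $\tau\|\nabla b\|^2\le C$. The entropy is
bounded, so the Poincar\'e inequality gives $\|b\|\le C$.

Multiply Perelman's Harnack inequality
$\tau(2\Delta b-|\nabla b|^2+R)+b-2n\le0$ \cite[Section~9]{Perelman} by
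$\chi^2$ and integrate by parts. We obtain
\[
   \tau\int\chi^2|\nabla b|^2\,\d\nu
   \le4\tau\int\chi|\nabla\chi||\nabla b|\,\d\nu
      +\int\chi^2(2n-b-\tau R)\,\d\nu\le C\sqrt\tau .
\]
Given $\epsilon\in(0,\frac12)$, we can therefore choose $\bar t$ so close to
$T$ that, for all large $i$ and $0<\tau\le\tau_*$,
\begin{equation}\label{eq:small}
   \|\vartheta\|+\sqrt\tau\,\bigl\||\vartheta||\nabla b|\bigr\|\le\epsilon,
   \qquad G\le(n+1)\tau,\qquad\WW\ge\mu_*-\epsilon .
\end{equation}
The last inequality uses $\WW(\tau)\ge\WW(\tau_*)\ge\mu(g_{\bar t},\tau_*)$
and the continuity of $\mu$ in the scale.

We can also arrange \eqref{eq:H0}. Its lower bound follows from $R\ge-C$ and
$Q_i\ge1$. If $\Lambda=\infty$, its upper bound follows from
$\bar R\le n/\tau$. If $\Lambda<\infty$, it follows because
$(T-t)R\le\frac32\Lambda\le2Q_i$ on $[\bar t,T)$, once $\bar t$ is close to
$T$ and $i$ is large.

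\medskip\noindent\emph{The energy.}
Constants now depend only on $n$. The form $\partial_t\alpha+\Delta_\d\alpha$
differs from $\dc\tr\vartheta$ by an exact form. By \eqref{eq:hodge}, an
integration by parts, and \eqref{eq:small},
\begin{equation}\label{eq:Bprime}
   \bigl|B'-2\|\nabla\alpha\|^2\bigr|=2\,|(\dc\tr\vartheta,\alpha)|
   \le C\epsilon\bigl(\|\nabla\alpha\|+\sqrt{B/\tau}\bigr).
\end{equation}
Comparison with an exact form that agrees with $\dc F$ at the base point shows
that $B(0+)=0$. By \eqref{eq:Bprime}, $\|\nabla\alpha\|^2$ is then integrable
near $\tau=0$. Put
\[
   U=2\int_0^\tau q^2\,\d\sigma,\qquad
   P=U+G=2\int_0^\tau\bigl(\|H\|^2+\|S\|^2\bigr)\d\sigma,\qquad
   B^*=\sup_{(0,\tau]}B .
\]
Integrate \eqref{eq:Bprime}, using \eqref{eq:alpha} and Cauchy--Schwarz. This
gives
\[
   |B-P|\le C\epsilon\bigl(\sqrt{\tau P}+\tau+\sqrt{\tau B^*}\bigr).
\]
Both $P$ and the right side are nondecreasing, so $B^*\le C(P+\tau)$. Since
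$P\le U+(n+1)\tau$, it follows that $|B-P|\le C\epsilon\tau(1+\sqrt y)$. For
$\epsilon\le\epsilon(n)$, Lemma~\ref{lem:identities} now gives \eqref{eq:H1}
and \eqref{eq:H2}.

\medskip\noindent\emph{Conclusion.}
At $\tau=\tau_*$ we are at the fixed smooth time $\bar t$. There
$\|\beta\|\le\|\d F\|+\tau\|\d b\|$ and $z$ are bounded independently of $i$.
By \eqref{eq:H1}, so is $y(\tau_*)$. But $\tau_*/\lambda_i\to\infty$, so
alternative (b) fails for large $i$. Hence
$\Lambda\le C_0e^{2\epsilon-2\mu_*}$, and we let $\epsilon\to0$.
\end{proof}

\section{Growth of the dimensional constant}\label{sec:growth}

\subsection{An explicit lower bound for the density}

That $\Theta$ is bounded below in terms of $n$ is J.~Zhang's theorem. We need
an explicit value, so we include a proof. The upper bound in
Theorem~\ref{thm:growth} follows from Theorem~\ref{thm:main} and the next
proposition.

\begin{proposition}\label{prop:density}
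Every K\"ahler--Ricci shrinker of complex dimension $n$ satisfies
$\Theta\ge(en^3)^{-n}$.
\end{proposition}

\begin{proof}
By Sun--Zhang \cite[Theorem~3.1]{SZ}, $X$ is quasi-projective and has a
projective morphism $\pi:X\to Y$ onto an affine variety, with $L=-K_X$
relatively ample. The compact torus $\mathbb T$ generated by $J\nabla f$ acts
algebraically. If $X$ is compact, $Y$ is a point. Put $m_0=n(n+1)/2$.

We first show that $m_0L$ is globally generated. Extend $\pi$ to projective
compactifications $\bar X\to\bar Y$. We choose them so that $\bar X$ is smooth
and carries an ample $\mathbb Q$-divisor $\bar L$ with
$\bar L|_X\sim_{\mathbb Q}L$, and so that $\bar Y\setminus Y$ supports an ample
divisor. Add to $\bar L$ a large multiple of the pullback of this divisor.
Then $\bar L^{\dim Z}\cdot Z\ge1$ for every positive-dimensional subvariety $Z$
that meets $X$. For $Z$ contained in a fiber, this holds because $L$ is a line
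bundle.

Let $x\in X$, and let $c\in(m_0,m_0+1)$ be rational. The construction of
Angehrn--Siu \cite{AS}, in the form \cite[Theorem~6.4]{Kollar}, gives an
effective $\mathbb Q$-divisor $D\equiv c\bar L$ whose non-klt locus has $x$ as
an isolated point. Since $(m_0+1)L-D$ is relatively ample and $Y$ is affine,
Nadel vanishing gives a section of $K_X+(m_0+1)L=m_0L$ that does not vanish
at $x$.

Let $p$ be a minimum point of $f$. The sections of $m_0L$ that vanish at $p$
generate an ideal $\mathfrak a\subset\mathfrak m_p$ with finite zero set. The
multiplier ideal of $\mathfrak a^{k+n}$ is contained in $\mathfrak m_p^{k+1}$.
By Nadel vanishing again, $mL$ generates $k$-jets at $p$ for $m=(k+n)m_0$.

Choose holomorphic coordinates $w_i$ at $p$ that diagonalize $\mathbb T$. Then
$\nabla f(\log|w_i|^2)=\xi_i$ is a nonnegative constant, and
\[
   \sum_i\xi_i=\Delta f(p)=n-f(p).
\]
Taking weight components, we find $\mathbb T$-eigensections $s_0,\dots,s_n$ of
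$mL$ whose $k$-jets in the coordinate frame are $1,w_1^k,\dots,w_n^k$. Choose
also finitely many eigensections $\sigma_l$ of $mL$ with no common zero.

Give $L$ the Hermitian metric defined by $e^{-f}\d V$. Its curvature is
$\varpi=\omega/2$, so $\Theta=(2\pi)^{-n}\int e^{-f}\varpi^n/n!$. For a smooth
$\mathbb T$-invariant function $\varphi$, put
\[
   \varpi_\varphi=\varpi+\tfrac12\ddc\varphi,\qquad
   f_\varphi=f+\nabla f(\varphi).
\]
Then $f_\varphi$ is a Hamiltonian for $2J\nabla f$ with respect to
$\varpi_\varphi$. For an eigensection $s$ of $mL$, the function
$f+m^{-1}\nabla f(\log|s|^2)$ is constant. Its value is $f(p)$ for $s_0$ and
$f(p)+k\xi_i/m$ for $s_i$. These values are at most $n$.

For $\delta>0$, take
\[
   \varphi=\frac1m\log\Bigl(\sum_{i=1}^n|s_i|^2+\delta^{2k}|s_0|^2
            +\delta^{4k}\sum_l|\sigma_l|^2\Bigr).
\]
Then $\varpi_\varphi\ge0$. At each point, $f_\varphi$ is a convex combination
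of the constants attached to these sections, so it is bounded. Hence
$f_{a\varphi}=(1-a)f+af_\varphi$ is proper, locally uniformly in $a\in[0,1)$.
By Stokes' theorem, as in Duistermaat--Heckman \cite{DH}, the integral
$\int h(f_{a\varphi})\varpi_{a\varphi}^n$ is independent of $a\in[0,1)$ for
each $h\in C_c^\infty(\mathbb R)$. Letting $a\to1$ and using Fatou's lemma,
\[
   \Theta\ge\frac1{(2\pi)^nn!}\int_Xe^{-f_\varphi}\varpi_\varphi^n .
\]

Substitute $w=\delta v$ and let $\delta\to0$. On compact subsets of
$\mathbb C^n$ we have $\limsup f_\varphi\le n$, and $\varpi_\varphi$ converges
to $\frac1{2m}\ddc\log(1+\sum|v_i|^{2k})$. The $n$th power of this form has
total mass $(2\pi k/m)^n$. Therefore $\Theta\ge e^{-n}(k/m)^n/n!$. Finally let
$k\to\infty$, and use $m_0\le n^2$ and $n!\le n^n$.
\end{proof}

\subsection{Shrinkers with exponentially large scalar curvature}

Let $X$ be a toric Fano manifold with anticanonical polytope
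$\mathcal P=\{\ell_i\ge0\}\subset\mathbb R^n$, where $\ell_i(0)=1$. By
Wang--Zhu \cite{WZ}, $X$ carries a shrinker. Its potential $f$ is an affine
function of the moment map, and the measure $e^{-f}\d x$ on $\mathcal P$ has
barycenter $0$.

\begin{lemma}\label{lem:toric}
For every $i$, this shrinker satisfies
$\max_XR\ge\max_{\mathcal P}\ell_i-n-1$.
\end{lemma}

\begin{proof}
Write $\ell=\ell_i$ and fix $v\in\mathcal P$. The vector field
$(v-x)\ell e^{-f}$ points weakly inward along $\partial\mathcal P$, so its
divergence has nonpositive integral. That divergence is
\[
   \bigl(\ell(v)-(n+1)\ell-f(v)\ell+f\ell\bigr)e^{-f}.
\]
The weighted mean of $\ell$ is $1$, and $f\ell\ge0$. Thus
$f(v)\ge\ell(v)-n-1$. At a maximum point of $f$ on $X$ we have $R=f$, which
proves the lemma.
\end{proof}

Our examples are towers of projective bundles. Debarre \cite{Debarre} used
such towers to produce Fano manifolds of large degree.

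\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Only the lower bound remains, and it is trivial for $n\le2$. Let
$k=\lfloor n/3\rfloor\ge1$. Consider the polytope of points
$(\ell_{j,i})_{1\le j\le k,\,0\le i\le3}$ with nonnegative coordinates such
that
\[
   \sum_{i=0}^3\ell_{k,i}=4,\qquad
   \sum_{i=0}^3\ell_{j,i}=1+3\ell_{j+1,0}\quad(1\le j<k).
\]
It has dimension $3k$. The right sides are positive, so each vertex has
exactly one nonzero coordinate for each $j$. By descending induction on $j$,
these $k$ coordinates are integral affine functions of the other $3k$. Hence
the polytope is a smooth lattice polytope.

The point with all coordinates equal to $1$ has lattice distance one from
every facet. With this point as origin, we obtain the anticanonical polytope
of a toric Fano manifold $X$.

At the vertex where the nonzero coordinates are the $\ell_{j,0}$, we have
$\ell_{1,0}=\frac12(3^{k+1}-1)$. By Lemma~\ref{lem:toric}, the shrinker
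$X\times\mathbb C^{n-3k}$ satisfies
\[
   \sup R\ge\tfrac12(3^{k+1}-1)-3k-1\ge\tfrac12\,3^{n/3}-n-2 .\qedhere
\]
\end{proof}

\end{document}
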